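\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}
\usepackage[left=3cm,right=3cm]{geometry}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\diag}{\operatorname{diag}}
\DeclareMathOperator*{\Lim}{Lim}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
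\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newenvironment{proofof}[1]{\par\noindent{\em Proof of #1.}}%
                        {\hspace*{\fill}\nobreak$\Box$\par\medskip}

\title{The density of Calabi--Yau double covers and other \\
       genus one fibrations having a rational point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the probability that a random double cover of
  $\PP^m \times \PP^1$, branched in bidegree $(d,4)$, has a rational
  point. For all $m \geq 2$ and all even $d$ we show that it is the
  product of the local probabilities. Thus the Hasse principle holds for
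  $100\%$ of the members of a complete family of Calabi--Yau varieties
  in every dimension at least $3$. For Calabi--Yau double covers of
  $(\PP^1)^n$, $n \geq 3$, local solubility almost always implies that
  the rational points are Zariski dense. We produce a fibre whose class
  generates the $2$-Selmer group of its Jacobian, and then apply the
  recently announced $2$-converse theorem for elliptic curves.
\end{abstract}

\section{Introduction}

Let $P = \PP^{m_1} \times \cdots \times \PP^{m_r}$, with all
$m_i \geq 1$, have dimension $m$ and coordinates $t = (t_1,\ldots,t_r)$.
Fix positive even integers $d_1,\ldots,d_r$. An integral form of
multidegree $(d_1,\ldots,d_r,4)$ is a polynomial
\[
  F(t;x,z) = A_0(t)x^4 + A_1(t)x^3z + A_2(t)x^2z^2 + A_3(t)xz^3 + A_4(t)z^4
\]
where each $A_j$ has coefficients in $\Z$ and is homogeneous of degree
$d_i$ in the block $t_i$. The equation $y^2 = F(t;x,z)$ defines a double
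cover $X_F$ of $P \times \PP^1$. Its fibre over $t \in P$ is the curve
$y^2 = F_t(x,z)$, where $F_t = F(t;x,z)$ is a binary quartic. We call a
variety {\em locally soluble} if it has points over $\R$ and over every
$\Q_p$.

For general $F$ the variety $X_F$ is smooth, and for $m \geq 1$ it is
simply connected. It is Calabi--Yau if $d_i = 2m_i+2$ for all $i$, and
has positive Kodaira dimension if some of these degrees are increased.
The first examples for us are the Calabi--Yau threefolds branched in
degree $(6,4)$ over $\PP^2 \times \PP^1$ and in degree $(4,4,4)$ over
$(\PP^1)^3$. Writing $N$ for the number of coefficients of $F$, we put
\begin{equation}\label{def:global}
\rho_{\rm glob} = \lim_{H \to \infty}
\frac{ \# \left\{ \begin{array}{c}
  \text{integral forms $F$ with coefficients in $[-H,H]$} \\
  \text{such that $X_F(\Q) \neq \emptyset$}
\end{array} \right\} }{(2H)^{N}}
\end{equation}
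whenever the limit exists. Replacing $\Q$ by $\R$ or $\Q_p$ defines
$\rho_\infty$ and $\rho_p$.

The probability that a random quadratic form has a zero, or a totally
isotropic subspace of given dimension, is a product of local factors
\cite{BCFJK}, \cite{DF}. In that problem each form satisfies the Hasse
principle. Poonen and Voloch \cite{PV} conjectured the same product
formula for Fano hypersurfaces. It was proved by Browning, Le Boudec and
Sawin \cite{BLS}, and for cubic surfaces by Browning and Zanoli
\cite{BZ}. Once the canonical class is trivial the formula can fail. The
curve $y^2 = f(x,z)$ attached to a binary quartic is cut out by two
quadratic forms in four variables, and Bhargava \cite{B} showed that a
positive proportion of these curves violate the Hasse principle, while a
positive proportion have a point. We show that the formula holds again
for families of such curves over a base of dimension at least two,
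however large the degrees.

\begin{theorem}\label{thm:glob}
  Suppose that $m \geq 2$. Then $100\%$ of the locally soluble $X_F$
  have infinitely many rational points. The limit \eqref{def:global}
  exists, and
  \[ \rho_{\rm glob} = \rho_\infty \prod_p \rho_p > 0. \]
\end{theorem}

The last step in the proof uses the $2$-converse theorem for elliptic
curves over $\Q$ (Theorem~\ref{thm:converse}), which is so far available
only as a preprint \cite{OA}. Finiteness of the $2$-primary part of the
Tate--Shafarevich group would serve equally well. Our main theorem,
which follows, uses neither statement.

\begin{theorem}\label{thm:main}
  Suppose that $m \geq 2$, and let $D \geq 1$. Then $100\%$ of the $F$
  for which $X_F$ is locally soluble have the following property. For
  every non-zero multihomogeneous $G \in \Q[t]$ of degree at most $D$
  there is a point $t \in P(\Q)$ with $G(t) \neq 0$ such that
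  \begin{enumerate}
  \item the quartic $F_t$ has Galois group $S_4$,
  \item the curve $y^2 = F_t(x,z)$ is locally soluble, and
  \item the $2$-Selmer group of its Jacobian has order $2$.
  \end{enumerate}
\end{theorem}

When $X_F$ has enough genus one fibrations, Theorems~\ref{thm:main}
and~\ref{thm:converse} give more.

\begin{corollary}\label{cor:dense}
  Let $n \geq 3$. Among the locally soluble Calabi--Yau double covers of
  $(\PP^1)^n$ branched in multidegree $(4,\ldots,4)$, $100\%$ have a
  Zariski dense set of rational points.
\end{corollary}

The closest earlier results concern Kummer varieties. Skorobogatov and
Swinnerton-Dyer \cite{SSD}, and Harpaz and Skorobogatov \cite{HS}, proved
the Hasse principle for certain families of these, assuming finiteness of
Tate--Shafarevich groups. Colliot-Th\'el\`ene and Skorobogatov \cite{CTS}
have used \cite{OA} to remove that assumption for some Kummer surfaces.
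The idea, which goes back to Swinnerton-Dyer, is to choose a quadratic
twist that shrinks the $2$-Selmer group while keeping a given class in
it. We borrow this idea, together with the twisting formula of Mazur and
Rubin \cite{MR}. A Kummer variety comes with all the quadratic twists of
one torsor. In our complete linear systems the $2$-torsion field moves
with $t$, and no two fibres need be twists of each other. We therefore
let a twist carry a fibre of one $X_F$ to a fibre of another.

The proof has two steps. Suppose that Theorem~\ref{thm:main} fails for a
set of $F$ of positive upper density. In the first step we take the
fibres of these exceptional $F$, and pass to a limiting measure $\nu$ on
the space of adelic binary quartics. Pairwise independence of the fibres
shows that quartics of Selmer rank one have limiting density zero
$\nu$-almost everywhere. Second moment arguments of this kind were used
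for random conic bundles in \cite{SS} and \cite{FS}. We also show that
$\nu$ gives the expected mass to quartics that are twists by a large
prime. Such quartics lie close to cuspidal fibres, which occur in
codimension two, and this is where we need $m \geq 2$.

In the second step we show that no such $\nu$ exists. One kind of twist
lowers the Selmer rank. Another keeps the rank fixed and moves the
quartic into any prescribed position. The counting theorems of Bhargava
and Shankar \cite{BS} and of Bhargava, Shankar and Swaminathan \cite{BSS}
replace the Chebotarev theorem in supplying the primes. The argument
gives no rate of convergence, and it does not cover surfaces
(Remark~\ref{rem:surfaces}).

Section~\ref{sec:background} contains the facts we need about binary
quartics and their twists. In Section~\ref{sec:global} we deduce
Theorem~\ref{thm:glob} and Corollary~\ref{cor:dense} from
Theorem~\ref{thm:main}. The counting results are in
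Section~\ref{sec:count}, and the two steps are carried out in
Sections~\ref{sec:step1} and~\ref{sec:step2}.

\section{Background on binary quartic forms}
\label{sec:background}

We write $V$ for the space of binary quartics
$f = f_0x^4 + f_1x^3z + f_2x^2z^2 + f_3xz^3 + f_4z^4$. The invariants of
$f$ are
\[ I = 12f_0f_4 - 3f_1f_3 + f_2^2, \qquad
   J = 72f_0f_2f_4 + 9f_1f_2f_3 - 27f_0f_3^2 - 27f_1^2f_4 - 2f_2^3, \]
and its discriminant is $\Delta = (4I^3-J^2)/27$. If $\Delta \neq 0$
then $C_f : y^2 = f(x,z)$ has genus one, and its Jacobian is
\[ E_f = E_{I,J} : \quad y^2 = x^3 - 27Ix - 27J, \]
with discriminant $2^4 3^{12}\Delta$. We say that $f$ is soluble over a
field, or locally soluble, if $C_f$ is.

\begin{lemma}\label{lem:cover}
  Let $I, J \in \Z$ with $4I^3 \neq J^2$, and put $E = E_{I,J}$.
  \begin{enumerate}
  \item A quartic $f \in V(\Q)$ with invariants $I,J$ defines a class
    $\xi_f \in H^1(\Q,E[2])$, which becomes trivial over a field $K$ if
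    and only if $f$ has a root in $\PP^1(K)$. The Galois action on
    $E[2]$ is obtained from that on the roots of $f$ through the map
    $S_4 \to S_3$.
  \item The map $f \mapsto \xi_f$ is a bijection from the locally
    soluble $f \in V(\Q)$ with invariants $I,J$, modulo the action
    $f \mapsto (\det\gamma)^{-2} f((x,z)\gamma)$ of $\PGL_2(\Q)$, to
    $\Sel_2(E)$.
  \item Every element of $\Sel_2(E)$ is represented by an integral
    quartic with invariants $6^4I, 6^6J$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  These results are due to Birch and Swinnerton-Dyer; see
  \cite[Section 3]{BS}. For (iii) we multiply the integral quartic given
  there by a suitable square.
\end{proof}

\begin{lemma}\label{lem:local}
  Let $p$ be odd and $f \in V(\Z_p)$. If $f$ is not soluble over $\Q_p$
  then $f$ mod $p$ is a constant times a square, and $p^2 \mid \Delta(f)$.
\end{lemma}

\begin{proof}
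  If $f$ mod $p$ is not of this form then $C_f$ mod $p$ is geometrically
  integral of arithmetic genus one. If it is smooth then it has an
  $\F_p$-point. Otherwise its normalisation has $p+1$ points, of which at
  most two lie over the singular point. In both cases Hensel's lemma
  applies. The last assertion holds because $\Delta$ and its partial
  derivatives vanish at every constant multiple of a square.
\end{proof}

\begin{definition}
  For $s \geq 1$ let $\cS_s$ be the set of locally soluble $f \in V(\Z)$
  with Galois group $S_4$ and $\dim_{\F_2} \Sel_2(E_f) = s$.
\end{definition}

If $f$ has Galois group $S_4$ then $E_f(\Q)[2] = 0$ and $\xi_f \neq 0$.
So every such $f$ that is integral and locally soluble lies in some
$\cS_s$. Conditions (i)--(iii) of Theorem~\ref{thm:main} say that
$F_t \in \cS_1$.

\begin{theorem}[The $2$-converse theorem]\label{thm:converse}
  Let $E/\Q$ be an elliptic curve whose $2^\infty$-Selmer group has
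  $\Z_2$-corank one. Then $E(\Q)$ has rank one.
\end{theorem}

\begin{proof}
  This is part of \cite[Theorem 1.1]{OA}.
\end{proof}

\begin{corollary}\label{cor:rankone}
  If $f \in \cS_1$ then $C_f(\Q)$ is infinite.
\end{corollary}

\begin{proof}
  The Cassels--Tate pairing is alternating and $E_f(\Q)[2] = 0$, so
  $\dim \Sel_2(E_f)$ exceeds the $2^\infty$-Selmer corank by an even
  non-negative integer. Hence the corank is one, and so is the rank. It
  follows that $E_f(\Q)/2E_f(\Q) = \Sel_2(E_f)$, and so $C_f \cong E_f$.
\end{proof}

Next we describe twisting. Invertible matrices act on quartics by
\begin{equation}\label{action}
  (\gamma \cdot g)(x,z) = (\det \gamma)^{-1} g((x,z)\gamma).
\end{equation}
The exponent differs from that in Lemma~\ref{lem:cover}(ii). As a result
$C_{\gamma \cdot g}$ and $E_{\gamma \cdot g}$ are the quadratic twists of
$C_g$ and $E_g$ by $\det\gamma$, and
$\Delta(\gamma \cdot g) = (\det\gamma)^6\Delta(g)$. The linear map
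$g \mapsto \gamma \cdot g$ has determinant $(\det\gamma)^5$.

\begin{definition}
  Let $\ell \geq 5$ be a prime, and let $\gamma \in M_2(\Z_\ell)$ have
  determinant of valuation one. The {\em image} and {\em kernel} of
  $\gamma$ are those of the map $v \mapsto v\gamma$ on $\F_\ell^2$,
  viewed as points of $\PP^1(\F_\ell)$. Let $R_\gamma$ be the set of
  $g \in V(\Z_\ell)$ such that $\ell \nmid \Delta(g)$ and $g$ mod $\ell$
  vanishes at the image of $\gamma$. Let $T_\ell$ be the union of the
  sets $\gamma \cdot R_\gamma$ over all such $\gamma$.
\end{definition}

\begin{lemma}\label{lem:RT}
  \begin{enumerate}
  \item The set $R_\gamma$ has measure at most $1/\ell$. A quartic lies
    in $R_\gamma$ for at most four choices of the image of $\gamma$.
  \item The set $\gamma \cdot R_\gamma$ lies in $V(\Z_\ell)$ and depends
    only on the kernel of $\gamma$. Its members have a root mod $\ell$ of
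    multiplicity exactly three at this kernel, so different kernels give
    disjoint sets. If the kernel is $(1:0)$ then its members satisfy
    \begin{equation}\label{cusp}
      \ell^3 \mid f_0, \qquad \ell^2 \mid f_1, \qquad \ell \mid f_2.
    \end{equation}
  \item The set $T_\ell$ has measure at most $2\ell^{-5}$, and is stable
    under $\GL_2(\Z_\ell)$ and under multiplication by units.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Part (i) is clear. Matrices with the same kernel differ by right
  multiplication by $\GL_2(\Z_\ell)$, and this does not change
  $\gamma \cdot R_\gamma$. So for (ii) we may take $\gamma = \diag(\ell,1)$.
  Then $g \in R_\gamma$ has $\ell \mid g_4$ and $\ell \nmid g_3$, and the
  coefficients of $\gamma \cdot g$ are
  $(\ell^3g_0, \ell^2g_1, \ell g_2, g_3, g_4/\ell)$. Finally there are
  $\ell+1$ kernels, and $\gamma$ multiplies measures by $\ell^{-5}$.
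\end{proof}

\begin{definition}
  Let $M$ be a positive multiple of $24$. A quartic $g \in V(\Z)$ is
  {\em $M$-tame} if every integer $q$ with $q^2 \mid \Delta(g)$ divides
  $M$. A prime $\ell \geq 5$ is {\em lowering} for $g$ if
  $\ell \nmid \Delta(g)$, the form $g$ has exactly two roots in
  $\PP^1(\F_\ell)$, and the map $\Sel_2(E_g) \to H^1(\Q_\ell,E_g[2])$ is
  non-zero.
\end{definition}

\begin{lemma}\label{lem:twist}
  Let $g \in \cS_s$ be $M$-tame and let $\ell \equiv 1 \pmod M$ be prime.
  Let $\gamma \in M_2(\Z)$ have determinant $\ell$, and suppose that
  $g \in R_\gamma$.
  \begin{enumerate}
  \item If $g$ has exactly one root in $\PP^1(\F_\ell)$ then
    $\gamma \cdot g \in \cS_s$.
  \item If $\ell$ is lowering for $g$ then $s \geq 2$ and
    $\gamma \cdot g \in \cS_{s-1}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  The quartic $f = \gamma \cdot g$ is integral with Galois group $S_4$.
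  It is soluble over $\R$ and over $\Q_p$ for $p \mid M$, since $\ell$ is
  a square in these fields. It has a root over $\Q_\ell$, and
  Lemma~\ref{lem:local} deals with the remaining primes.

  The places dividing $M\infty$ split in $\Q(\sqrt\ell)$. At every other
  prime $E_g$ has good reduction, or multiplicative reduction with
  discriminant of valuation one, and it has good reduction at $\ell$.
  Put $a = \dim E_g(\Q_\ell)[2]$, and let $b$ be the dimension of the
  image of $\Sel_2(E_g)$ in $H^1(\Q_\ell,E_g[2])$. Under these hypotheses
  \cite[Corollary 3.4]{MR} states that
  \[ \dim \Sel_2(E_f) = \dim \Sel_2(E_g) + a - 2b
     \qquad \text{if } a - b \leq 1. \]
  In case (i) Frobenius acts on the roots of $g$ as a $3$-cycle, so
  $a = b = 0$. In case (ii) it acts as a transposition, and $a = b = 1$.
\end{proof}

Finally we record a consequence of the equidistribution of Hecke points.

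\begin{lemma}\label{lem:hecke}
  Let $U \subset \SL_2(\R)$ be open and non-empty, and let
  $\sigma \in \SL_2(\Z/M\Z)$. There exists $\kappa > 0$ such that, for
  all large primes $\ell \equiv 1 \pmod M$, at least $\kappa\ell$
  matrices $\gamma \in M_2(\Z)$ satisfy $\det\gamma = \ell$,
  $\gamma/\sqrt\ell \in U$ and $\gamma \equiv \sigma \pmod M$.
\end{lemma}

\begin{proof}
  Lifting $\sigma$ to $\SL_2(\Z)$ and translating $U$, we may suppose
  $\sigma = 1$. The matrices of determinant $\ell$ congruent to $1$ mod
  $M$ form one double coset of $\Gamma(M)$, consisting of $\ell+1$ single
  cosets. After division by $\sqrt\ell$ these equidistribute in
  $\Gamma(M)\backslash\SL_2(\R)$; see \cite{COU} or \cite{EO}.
\end{proof}

\section{Global densities}
\label{sec:global}

Here we assume Theorem~\ref{thm:main} and prove the other results stated
in the introduction. We write $W$ for the space of forms $F$.

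\begin{lemma}\label{lem:prod}
  The $F \in W(\Z)$ for which $X_F$ is locally soluble have density
  $\rho_\infty \prod_p \rho_p$, and this is positive.
\end{lemma}

\begin{proof}
  For each place $v$, the $F \in W(\Q_v)$ with $X_F(\Q_v) \neq \emptyset$
  form a closed set with non-empty interior. By the implicit function
  theorem its boundary consists of $F$ with $X_F$ singular, and so has
  measure zero. Let $f$ be the coefficient in $F$ of
  $\prod_i t_{i0}^{d_i}$, so that $C_f$ is a fibre of $X_F$. If $p$ is
  odd and $X_F(\Q_p) = \emptyset$ then $f$ mod $p$ is a constant times a
  square. The coprime polynomials $\Delta(f)$ and
  $f_1^3 - 4f_0f_1f_2 + 8f_0^2f_3$ then both vanish mod $p$. So
  $\rho_p = 1 - O(p^{-2})$, and \cite[Lemmas 20 and 21]{PS} give the
  product formula.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:glob}}
  By Theorem~\ref{thm:main} and Corollary~\ref{cor:rankone}, $100\%$ of
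  the locally soluble $X_F$ have a fibre with infinitely many rational
  points. Now apply Lemma~\ref{lem:prod}.
\end{proofof}

\begin{proofof}{Corollary~\ref{cor:dense}}
  Here $P = (\PP^1)^{n-1}$, and forgetting any one of the $n$ factors
  gives a fibration of $X_F$ by curves $C_f$. If $\Delta(f) \neq 0$ then
  the difference of the two points of $C_f$ above $(x:z)$ is a point of
  $E_f$, defined up to sign. It has order at most $12$ for only finitely
  many $(x:z)$. So there is a non-zero bihomogeneous polynomial
  $\Theta(f;x,z)$ over $\Q$ that vanishes whenever $\Delta(f) = 0$ or
  this order is at most $12$. By Mazur's theorem \cite{M}, if $C_f$ has a
  rational point with $\Theta \neq 0$ then it has infinitely many.

  Evaluating $\Theta$ on each of the $n$ fibrations and multiplying, we
  obtain a form $\Theta_F$ on $(\PP^1)^n$ whose degree depends only on
  $n$. Each factor is a non-zero polynomial in $F$ and the coordinates,
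  so $\Theta_F \neq 0$ for $100\%$ of $F$. Let $G(t)$ be a non-zero
  coefficient of $\Theta_F$, viewed as a polynomial in $x$ and $z$. For
  $100\%$ of the locally soluble $X_F$, Theorem~\ref{thm:main} and
  Corollary~\ref{cor:rankone} give a fibre with $G(t) \neq 0$ and with
  infinitely many rational points. So the set $Y$ of points of
  $(\PP^1)^n$ that lift to $X_F(\Q)$ and satisfy $\Theta_F \neq 0$ is
  non-empty.

  Each of the $n$ coordinate lines through a point of $Y$ contains
  infinitely many points of $Y$. By induction on $j$, the Zariski closure
  of $Y$ contains $(\PP^1)^j \times \{(y_{j+1},\ldots,y_n)\}$ for every
  $y \in Y$. So $Y$ is dense. Since $X_F$ is irreducible for $100\%$ of
  $F$, and is finite over $(\PP^1)^n$, the result follows.
\end{proofof}

\section{Counting binary quartic forms}
\label{sec:count}

The {\em upper density} of a subset of $V(\Z)$ is taken with respect to
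the boxes $[-X,X]^5$. For a set of pairs $(I,J) \in \Z^2$ we use the
boxes $|I| \leq X^2$, $|J| \leq X^3$. Whenever we let $M \to \infty$ we
mean that $M$ runs through the factorials.

\begin{theorem}[Bhargava, Shankar, Swaminathan]\label{thm:BS}
  For a $\GL_2(\Z)$-invariant set $\cA \subset V(\Z)$, let $N(\cA;X)$ be
  the number of classes of irreducible $f \in \cA$ with $|I| \leq X^2$
  and $|J| \leq X^3$. Here $\GL_2(\Z)$ acts by substitution.
  \begin{enumerate}
  \item If $\cA$ is defined by congruences to a fixed modulus and has
    density $\delta$, then $\limsup X^{-5}N(\cA;X) \ll \delta$, with an
    absolute implied constant.
  \item If $\cA_Y$ is the set of $f$ with $p^2 \mid \Delta(f)$ for some
    prime $p > Y$, then $\limsup X^{-5}N(\cA_Y;X) \to 0$ as
    $Y \to \infty$.
  \item We have $\sum \#\Sel_2(E_{I,J})^2 \ll X^5$, the sum being over
    $|I| \leq X^2$, $|J| \leq X^3$ with $4I^3 \neq J^2$.
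  \end{enumerate}
\end{theorem}

\begin{proof}
  For (i) and (ii) see \cite[Theorems 2.1, 2.11 and 2.13]{BS}. Part (iii)
  follows from \cite[Theorem 1.1]{BSS}, which bounds the sum over
  isomorphism classes of curves. Indeed the equations $E_{I,J}$ obtained
  by scaling the coefficients of a reduced equation by $u^4$ and $u^6$
  contribute $O(X^5u^{-10})$, and we sum over $u \geq 1$.
\end{proof}

We transfer these results to boxes as follows. Up to an arbitrarily small
loss of density we may replace $[-X,X]^5$ by $XK$, where
$K \subset [-1,1]^5$ is compact and avoids $\Delta = 0$. The action of
$\PGL_2(\R)$ on $\{\Delta \neq 0\}$ is proper, so the elements carrying
some point of $XK$ into $XK$ lie in a compact set independent of $X$. In
particular each $\GL_2(\Z)$-class has $O_K(1)$ members in $XK$. By
Hilbert's irreducibility theorem we may also ignore the quartics whose
Galois group is not $S_4$.

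\begin{lemma}\label{lem:tame}
  The upper density of the quartics that are not $M$-tame tends to $0$ as
  $M \to \infty$.
\end{lemma}

\begin{proof}
  Theorem~\ref{thm:BS}(ii) handles the primes $p > Y$. For each
  $p \leq Y$, the density of the $f$ with $p^j \mid \Delta(f)$ tends to
  $0$ as $j \to \infty$.
\end{proof}

\begin{lemma}\label{lem:sparse}
  For each $\eps > 0$ there exists $\delta > 0$ such that, if
  $\cE \subset \Z^2$ has upper density at most $\delta$, then the locally
  soluble $f \in V(\Z)$ with $(I,J) \in \cE$ have upper density at most
  $\eps$. In particular the upper density of $\bigcup_{s > s_0} \cS_s$
  tends to $0$ as $s_0 \to \infty$.
\end{lemma}

\begin{proof}
  We may restrict to $M$-tame $f \in XK$, where $M$ and $K$ depend only
  on $\eps$. Suppose that $f$ and $(\det\gamma)^{-2}f((x,z)\gamma)$ are
  two such integral quartics, where $\gamma \in M_2(\Z)$ is primitive.
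  Put $q = |\det\gamma|$. After changes of variables over $\Z$ we have
  $\gamma = \diag(q,1)$, so that $q \mid f_3$ and $q^2 \mid f_4$. Since
  $\Delta$ lies in the ideal $(f_3^2,f_4)$ we get $q^2 \mid \Delta(f)$,
  and so $q \mid M$. By properness this leaves $O_{K,M}(1)$ choices for
  the original $\gamma$.

  By Lemma~\ref{lem:cover}(ii) there are therefore
  $O_{K,M}(\#\Sel_2(E_{I,J}))$ locally soluble $f$ as above with given
  invariants. The Cauchy--Schwarz inequality and
  Theorem~\ref{thm:BS}(iii) bound the sum over $\cE$ by
  $O_{K,M}(\delta^{1/2}X^5)$ for large $X$. For the last statement take
  $\cE$ to be the set of pairs with $\dim\Sel_2(E_{I,J}) > s_0$, which
  has upper density $O(4^{-s_0})$.
\end{proof}

The next lemma provides lowering primes whose size is independent of the
height.

\begin{lemma}\label{lem:lowering}
  Let $\cP$ be a finite set of primes $\ell \geq 5$. The set of
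  $g \in \bigcup_{s \geq 2}\cS_s$ having fewer than $|\cP|/10$ lowering
  primes in $\cP$ has upper density tending to $0$ as
  $|\cP| \to \infty$.
\end{lemma}

\begin{proof}
  For $h \in V(\Z)$ we put
  \[ \chi_\ell(h) = \left\{ \begin{array}{rl}
     1 & \text{if $\ell \nmid \Delta(h)$ and $h$ has exactly two roots
          in $\PP^1(\F_\ell)$;} \\
    -1 & \text{if $h$ is irreducible mod $\ell$;} \\
     0 & \text{otherwise.} \end{array} \right. \]
  Thus $\chi_\ell(h) \neq 0$ if and only if $\Delta(h)$ is a non-square
  mod $\ell$. Each of the values $\pm 1$ has density $1/4 + O(1/\ell)$.
  Call $h$ {\em balanced} if
  \[ \Big| \sum_{\ell \in \cP} \chi_\ell(h) \Big| \leq \frac{|\cP|}{50}
     \qquad \text{and} \qquad
     \Big| \sum_{\ell \in \cP} |\chi_\ell(h)| - \frac{|\cP|}{2} \Big|
     \leq \frac{|\cP|}{50}. \]
  By the Chinese remainder theorem and Chebyshev's inequality, the
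  unbalanced $h$ have density $O(1/|\cP|)$. Let $\cE$ be the set of
  $(I,J)$ such that some irreducible unbalanced $h$ has invariants
  $6^4I, 6^6J$. It has upper density $O(1/|\cP|)$ by
  Theorem~\ref{thm:BS}(i). By Lemma~\ref{lem:sparse} we may therefore
  suppose that the invariants $I,J$ of $g$ do not lie in $\cE$.

  Choose $\eta \in \Sel_2(E_g) \setminus \{0,\xi_g\}$. Represent $\xi_g$,
  $\eta$ and $\xi_g + \eta$ by integral quartics $h_1 = 36g$, $h_2$ and
  $h_3$ with invariants $6^4I, 6^6J$. They have no rational root, and no
  quadratic factor since $E_g(\Q)[2] = 0$. So they are irreducible, and
  hence balanced.

  If $\Delta(g)$ is a square or zero mod $\ell$ then all three
  $\chi_\ell(h_i)$ vanish. Otherwise the local Selmer condition at $\ell$
  is a group of order $2$, and $\chi_\ell(h_i) = 1$ exactly when the class
  of $h_i$ is trivial at $\ell$. In that case
  $\chi_\ell(h_3) = \chi_\ell(h_1)\chi_\ell(h_2)$. It follows that
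  \[ \tfrac14\big( |\chi_\ell(h_1)| + \chi_\ell(h_1)
       - \chi_\ell(h_2) - \chi_\ell(h_3) \big) \]
  equals $1$ if $\chi_\ell(h_1) = 1$ and $\chi_\ell(h_2) = -1$, and
  equals $0$ otherwise. When it equals $1$ the prime $\ell$ is lowering
  for $g$. Its sum over $\cP$ is at least
  $\frac14(\frac12 - \frac{4}{50})|\cP| > |\cP|/10$.
\end{proof}

\section{First step: From fibrations to measures}
\label{sec:step1}

Let $\cV = V(\R) \times V(\Zh)$, with Haar measure $\mu$ normalised in
the usual way. For $\lambda > 0$ and $f \in \cV$ we write $\lambda * f$
for the result of multiplying the real component by $\lambda$. A subset
of $V(\Z_\ell)$ is identified with its inverse image in $\cV$. We let
$\cV^{\rm sol}$ be the set of $f$ all of whose components are soluble.

If $\psi$ is a function on $\cV$, or on a similar product space, then
$\psi^{(\ell)}$ denotes its average over the $\ell$-adic component.
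Functions depending on only finitely many primes are dense in $L^1$ and
$L^2$. So $\psi^{(\ell)} \to \psi$ in either space as $\ell \to \infty$.

\begin{definition}
  Let $\Lim$ denote the limit along an ultrafilter on $[1,\infty)$ that
  contains all half-lines. Let $u_X$ be a uniformly bounded family of
  functions on $V(\Z)$. Its {\em limiting density} is the function
  $\phi \in L^\infty(\cV)$ such that
  \[ \Lim_X \, X^{-5} \sum_{f \in V(\Z)} u_X(f)\, w(f/X,f)
     = \int \phi\, w \, d\mu \qquad \text{for all } w \in C_c(\cV). \]
  It exists because the left hand side is $O(\|w\|_1)$. We write
  $\phi_\cA$ for the limiting density of the indicator function of a set
  $\cA$, and put $\phi_s = \phi_{\cS_s}$. Limiting densities on $W$ are
  defined in the same way.
\end{definition}

Taking limiting densities is linear and preserves inequalities. We often
use the following observation. If $\nu$ is a finite measure on $\cV$ that
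is absolutely continuous with respect to $\mu$, then
\begin{equation}\label{small}
  \int \phi_\cA \, d\nu \to 0 \quad
  \text{as the upper density of $\cA$ tends to $0$.}
\end{equation}
Indeed $0 \leq \phi_\cA \leq 1$, and $\phi_\cA \to 0$ in $L^1$ on every
compact set.

\begin{definition}\label{def:adm}
  A finite positive measure $\nu = \omega\mu$ on $\cV$, where
  $\omega \in L^1(\cV)$, is {\em admissible} if
  \begin{enumerate}
  \item $\nu(\cV^{\rm sol}) > 0$;
  \item $\nu(B) = 0$ implies $\nu(\lambda * B) = 0$ for all $\lambda > 0$;
  \item $\nu(B) = \int_B \omega^{(\ell)} d\mu + o(\ell^{-5})$ as
    $\ell \to \infty$, uniformly for Borel sets $B \subset T_\ell$.
  \end{enumerate}
\end{definition}

The aim of this section is the following proposition.

\begin{proposition}\label{prop:step1}
  If Theorem~\ref{thm:main} is false then there are an admissible measure
  $\nu$ and a choice of $\Lim$ such that $\int \phi_1 \, d\nu = 0$.
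\end{proposition}

Let $\cB \subset W(\Z)$ be the set of $F$ with $X_F$ locally soluble for
which the property in Theorem~\ref{thm:main} fails, and suppose that
$\cB$ has positive upper density. Choose an ultrafilter limit $\Lim_H$
along which this upper density is attained. Let $\beta$ be the limiting
density of $\cB$, restricted to $\cW = [-1,1]^N \times W(\Zh)$. We write
$dF$ for the uniform probability measure on $\cW$. Then
$\int \beta \, dF > 0$.

A tuple $t = (t_1,\ldots,t_r)$ over $\Z$ or $\Z_p$ is {\em primitive} if
each $t_i$ is. Let $\cT = \prod_v \cT_v$, where $\cT_p$ is the set of
primitive tuples over $\Z_p$ and $\cT_\infty$ is the set of real tuples
with all $t_i \neq 0$. We give $\cT$ the probability measure $d\tau$ that
is uniform on each $\cT_p$ and Gaussian on $\cT_\infty$. We define
\begin{equation}\label{def:nu}
  \nu(B) = \int_\cT \int_\cW \beta(F) 1_B(F_\tau) \, dF \, d\tau.
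\end{equation}
For each $\tau \in \cT$ the map $F \mapsto F_\tau$ sends $W(\R)$ onto
$V(\R)$ and $W(\Zh)$ onto $V(\Zh)$. So it pushes $\beta\,dF$ forward to a
measure $\omega_\tau\mu$, and $\nu = \omega\mu$ with
$\omega = \int \omega_\tau \, d\tau$. The map $\tau \mapsto \omega_\tau$
is continuous from $\cT$ to $L^1(\cV)$. This is because nearby points of
$\cT$ differ by an element of $\prod_i \GL_{m_i+1}(\R \times \Zh)$ close
to the identity, and this group acts continuously on
$L^1(W(\R) \times W(\Zh))$.

The hypothesis on $m$ is used only in the next lemma.

\begin{lemma}\label{lem:second}
  For $F \in W(\Z_\ell)$ let $n_\ell(F)$ be the probability that
  $F_t \in T_\ell$ for a random $t \in \cT_\ell$. If $m \geq 2$ then
  $\int n_\ell(F)^2 \, dF \leq 10\,\ell^{-10}$.
\end{lemma}

\begin{proof}
  The integral is the probability that $F_t$ and $F_{t'}$ both lie in
  $T_\ell$, for independent random $F$, $t$, $t'$. Let $j \geq 0$ be the
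  largest integer such that $t$ and $t'$ agree in $P(\Z/\ell^j\Z)$. The
  probability that $j \geq a$ is at most $\ell^{-ma}$.

  Fix $t$ and $t'$. After scaling by units and changing coordinates we
  have $t_i = (1,0,\ldots,0)$ and $t_i' = (1,\ell^{j_i},0,\ldots,0)$,
  with $j = \min j_i$. So $F_t$ is uniform on $V(\Z_\ell)$, and
  $F_{t'} - F_t$ is uniform on $\ell^jV(\Z_\ell)$ and independent of
  $F_t$. Suppose that $F_t \in T_\ell$. If $j = 0$ then
  $F_{t'} \in T_\ell$ with probability at most $2\ell^{-5}$. If
  $j \geq 1$ then $F_t$ and $F_{t'}$ have the same triple root mod
  $\ell$, which we move to $(1:0)$. For $F_{t'}$ to lie in $T_\ell$ the
  difference $F_{t'} - F_t$ must then satisfy~\eqref{cusp}. This has
  probability $\ell^{-3}$ if $j = 1$ and $\ell^{-1}$ if $j = 2$. The
  integral is therefore at most
  \begin{equation}\label{moment}
    2\ell^{-5} \big( 2\ell^{-5} + \ell^{-m-3} + \ell^{-2m-1}
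      + \ell^{-3m} \big),
  \end{equation}
  and for $m \geq 2$ this is at most $10\,\ell^{-10}$.
\end{proof}

\begin{lemma}\label{lem:adm}
  The measure~\eqref{def:nu} is admissible.
\end{lemma}

\begin{proof}
  (i) Let $\pi_v(F)$ be the probability that $F_t$ is soluble over $\Q_v$
  for a random $t \in \cT_v$. Then
  $\nu(\cV^{\rm sol}) = \int \beta(F) \prod_v \pi_v(F) \, dF$. Having a
  $\Q_v$-point is a closed condition on $F$. So for almost all $F$ with
  $\beta(F) > 0$, and for all $v$, the $v$-component of $F$ defines a
  smooth geometrically irreducible variety with a $\Q_v$-point. Its
  $\Q_v$-points are Zariski dense, so one of them lies on a smooth fibre.
  The nearby fibres are then soluble, and $\pi_v(F) > 0$. By
  Lemma~\ref{lem:local} the mean of $1 - \pi_p$ is $O(p^{-2})$. Hence
  $\sum_p (1 - \pi_p(F))$ converges almost everywhere, and the product is
  positive.

  (ii) Multiplying the real component of $\tau$ by a positive constant
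  preserves null sets, and multiplies the real component of $F_\tau$ by a
  power of that constant.

  (iii) Replace $\beta$ by $\beta^{(\ell)}$ in~\eqref{def:nu}. The
  $\ell$-adic component of $F_\tau$ becomes uniform and independent of the
  others, while the joint distribution of the others is unchanged. So the
  new measure is $\omega^{(\ell)}\mu$. For $B \subset T_\ell$,
  Lemma~\ref{lem:second} now gives
  \[ \Big| \nu(B) - \int_B \omega^{(\ell)} d\mu \Big|
     \leq \int |\beta - \beta^{(\ell)}| \, n_\ell \, dF
     \leq \sqrt{10}\, \ell^{-5} \, \|\beta - \beta^{(\ell)}\|_2
     = o(\ell^{-5}). \qedhere \]
\end{proof}

Let $u$ be the indicator function of $\cS_1$, and let $\Phi$ be its
limiting density for $\Lim_H$. We write ${\mathbb E}_F$ for the average
over $F \in W(\Z) \cap [-H,H]^N$.

\begin{lemma}\label{lem:pairs}
  Let $\Sigma$ be a finite set of primitive integer tuples, and let
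  $0 \leq c_t \leq 1$ for $t \in \Sigma$. Then
  \[ \Big| \sum_{t \in \Sigma} c_t \Big(
     \Lim_H {\mathbb E}_F \, 1_\cB(F) u(F_t)
     - \int \beta(F)\Phi(F_t) \, dF \Big) \Big|^2 \leq 2^r |\Sigma|. \]
\end{lemma}

\begin{proof}
  Let $\Psi : \cV \to [0,1]$ be continuous, and put
  $v_H(f) = u(f) - \Psi(f/H,f)$. Then $|v_H| \leq 1$, and $v_H$ has
  limiting density $\Phi - \Psi$. If $t$ and $t'$ represent different
  points of $P(\Q)$ then we claim that
  \begin{equation}\label{indep}
    \Lim_H {\mathbb E}_F \, v_H(F_t)v_H(F_{t'})
    = \int (\Phi-\Psi)(F_t)\,(\Phi-\Psi)(F_{t'}) \, dF.
  \end{equation}
  Indeed $F \mapsto (F_t,F_{t'})$ is surjective over $\Q$. So $W(\Z)$ has
  a sublattice $W_0 \oplus W_1 \oplus W_2$ of finite index such that this
  map kills $W_0$, and sends $W_1$ and $W_2$ isomorphically to
  $qV(\Z) \times 0$ and $0 \times qV(\Z)$, for some $q \geq 1$. Take a
  test function that is supported on one coset and is a product of
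  functions on the three summands. Its sum against $v_H(F_t)v_H(F_{t'})$
  is a product of three sums, and ultrafilter limits respect products.
  Such test functions span a dense subspace, and the boundary of the cube
  has measure zero. This proves~\eqref{indep}.

  Each point of $P(\Q)$ has $2^r$ primitive representatives. So by the
  Cauchy--Schwarz inequality
  \[ \Big| \Lim_H {\mathbb E}_F \, 1_\cB(F)
        \sum_{t} c_t v_H(F_t) \Big|^2
     \leq 2^r|\Sigma| + |\Sigma| \sum_t \int |\Phi-\Psi|(F_t) \, dF. \]
  On the left we have
  $\Lim_H {\mathbb E}_F \, 1_\cB(F)\Psi(F_t/H,F_t)
  = \int \beta(F)\Psi(F_t)\,dF$. It remains to let $\Psi \to \Phi$ almost
  everywhere, and to recall that the distribution of each $F_t$ is
  absolutely continuous.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:step1}}
  Put $n = m + r$ and $e = d_1 + \cdots + d_r$. Let
  $w : \cT_\infty \to [0,1]$ be continuous with compact support. For
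  $L \geq 1$ consider the sum over primitive integer tuples
  \[ S(L) = L^{-n} \sum_t w(t/L) \int \beta(F)\Phi(F_t)\,dF. \]
  If $F \in \cB$ then the $t$ with $u(F_t) = 1$ are zeros of a non-zero
  polynomial of degree at most $D$ in $n$ variables. So
  $\sum_t w(t/L)u(F_t) = O(L^{n-1})$, uniformly in $F \in \cB$. By
  Lemma~\ref{lem:pairs} we get $S(L) = O(L^{-1} + L^{-n/2})$, which tends
  to $0$.

  On the other hand, putting $\Phi_L(f) = \Phi(L^e * f)$, we have
  \[ S(L) = \int \Phi_L \cdot
     \Big( L^{-n} \sum_t w(t/L)\, \omega_{(t/L,\,t)} \Big) d\mu. \]
  The points $(t/L,t)$ equidistribute in $\cT$ with respect to a measure
  $d'\tau$ that is uniform on each $\cT_p$ and is a multiple of Lebesgue
  measure on $\cT_\infty$. Since $\omega_\tau$ is continuous in $\tau$,
  the bracket converges in $L^1(\cV)$ to $\int w\,\omega_\tau \, d'\tau$.

  Choose any ultrafilter limit $\Lim_L$, and define a new one by
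  $\Lim_X a(X) = \Lim_L \Lim_H a(L^eH)$. For this choice $\phi_1$ is the
  weak-$*$ limit of $\Phi_L$ along $\Lim_L$. Therefore
  \[ 0 = \Lim_L S(L)
       = \int_\cT w \int_\cV \phi_1 \, \omega_\tau \, d\mu \, d'\tau. \]
  As $w$ was arbitrary, the inner integral vanishes for almost all
  $\tau$, and so $\int \phi_1 \, d\nu = 0$. The measure $\nu$ is
  admissible by Lemma~\ref{lem:adm}.
\end{proofof}

\begin{remark}\label{rem:surfaces}
  For $m = 1$ the bound~\eqref{moment} has order $\ell^{-8}$, which is too
  large. This reflects the fact that a general pencil has no cuspidal
  fibre. In particular we prove nothing about the K3 surfaces branched in
  bidegree $(4,4)$ over $\PP^1 \times \PP^1$.
\end{remark}

\section{Second step: Lowering the Selmer rank}
\label{sec:step2}

Theorem~\ref{thm:main} follows at once from
Proposition~\ref{prop:step1} and the next result.

\begin{proposition}\label{prop:step2}
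  For every admissible measure $\nu$ and every choice of $\Lim$ we have
  $\int \phi_1 \, d\nu > 0$.
\end{proposition}

We fix $\nu = \omega\mu$ and $\Lim$, and put
$B_s = \{ f \in \cV : \phi_s(f) > 0 \}$. The group
$\SL_2(\R) \times \GL_2(\Zh)$ acts on $\cV$ by~\eqref{action}, preserving
$\mu$. For $\sigma$ in this group let
\[ \delta(\sigma) = \int |\omega(f) - \omega(\sigma \cdot f)| \, d\mu(f). \]
Then $\delta(\sigma) \to 0$ as $\sigma \to 1$.

\begin{definition}
  An {\em $\ell$-matrix} is an element
  $\gamma \in \SL_2(\R) \times M_2(\Zh)$ whose determinant has valuation
  one at $\ell$ and is a unit at all other primes. Its image, its kernel
  and the set $R_\gamma$ are those of its $\ell$-adic component. We write
  $\overline\gamma$ for the result of replacing that component by $1$.
\end{definition}

An integer matrix $\gamma$ of determinant $\ell$ gives an $\ell$-matrix
$\gamma^* = (\gamma/\sqrt\ell, \gamma)$, and
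$\gamma \cdot g = \ell * (\gamma^* \cdot g)$ for $g \in R_\gamma$. By the
product formula, $g \mapsto \gamma \cdot g$ is a measure preserving
homeomorphism between the open and closed subsets $R_\gamma$ and
$\gamma \cdot R_\gamma$ of $\cV$. It commutes with $g \mapsto (g/X,g)$.
So for $\cA, \cA' \subset V(\Z)$ we have
\begin{equation}\label{push}
  \gamma \cdot (\cA \cap R_\gamma) \subset \cA'
  \quad \Longrightarrow \quad
  \phi_{\cA'}(\gamma \cdot g) \geq \phi_\cA(g)
  \text{ for almost all } g \in R_\gamma.
\end{equation}

The next lemma says that an $\ell$-matrix which is close to $1$ away from
$\ell$ rarely carries a $\nu$-typical quartic into a $\nu$-null set.

\begin{lemma}\label{lem:move}
  Let $\gamma_1,\ldots,\gamma_k$ be $\ell$-matrices with distinct images
  and distinct kernels, and let $Z_1,\ldots,Z_k \subset \cV$ be
  $\nu$-null sets. Then
  \[ \sum_{i=1}^k \nu\{ g \in R_{\gamma_i} : \gamma_i \cdot g \in Z_i \}
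     \leq \frac{1}{\ell} \sum_{i=1}^k \delta(\overline\gamma_i)
     + \eps_\ell, \]
  where $\eps_\ell$ depends only on $\nu$ and $\ell$, and tends to $0$ as
  $\ell \to \infty$.
\end{lemma}

\begin{proof}
  For $g \in R_{\gamma_i}$ we have
  $\omega^{(\ell)}(\gamma_i \cdot g)
  = \omega^{(\ell)}(\overline\gamma_i \cdot g)$, and so
  \[ \omega(g) \leq |\omega(g) - \omega^{(\ell)}(g)|
     + |\omega^{(\ell)}(g) - \omega^{(\ell)}(\overline\gamma_i \cdot g)|
     + \omega^{(\ell)}(\gamma_i \cdot g). \]
  We integrate over the $i$th set and sum over $i$. By
  Lemma~\ref{lem:RT}(i) the first terms contribute at most
  $4\|\omega - \omega^{(\ell)}\|_1$. The second term does not depend on
  the $\ell$-adic component of $g$, and averaging does not increase $L^1$
  norms. So its integral over $R_{\gamma_i}$ is at most
  $\delta(\overline\gamma_i)/\ell$. Finally $\gamma_i$ multiplies $\mu$ by
  $\ell^{-5}$, and the sets $\gamma_i \cdot R_{\gamma_i}$ are disjoint. So
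  the third terms contribute $\ell^5 \int_Z \omega^{(\ell)} d\mu$, where
  $Z = \bigcup_i (Z_i \cap \gamma_i \cdot R_{\gamma_i})$. This is a
  $\nu$-null subset of $T_\ell$, and Definition~\ref{def:adm}(iii) shows
  that the contribution is $o(1)$.
\end{proof}

We first use the twists that leave the Selmer rank unchanged.

\begin{lemma}\label{lem:neutral}
  If $\nu(B_s) = 0$ then $\nu(\sigma \cdot B_s) = 0$ for all
  $\sigma \in \SL_2(\R) \times \SL_2(\Zh)$.
\end{lemma}

\begin{proof}
  Suppose not, so that $\int \omega(\sigma \cdot g)\phi_s(g)\,d\mu > 0$.
  By Lemma~\ref{lem:tame} and~\eqref{small} we can choose $M_0$ such that,
  if $\cA$ is the set of $M_0$-tame quartics in $\cS_s$, then
  $\psi(g) = \omega(\sigma \cdot g)\phi_\cA(g)$ has integral $c > 0$.

  Let $U$ be a neighbourhood of the real component of $\sigma$, and let
  $M$ be a multiple of $M_0$. For a prime $\ell \equiv 1 \pmod M$ let
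  $\gamma_1,\ldots,\gamma_k$ be the integer matrices of determinant $\ell$
  with $\gamma_i/\sqrt\ell \in U$ and $\gamma_i \equiv \sigma \pmod M$. We
  fix $U$ and $M$, independently of $\ell$, so that
  $\delta(\overline{\gamma_i^*\sigma^{-1}}) \leq c/5$ for all $i$, and so
  that $UU^{-1}$ and $U^{-1}U$ meet $\SL_2(\Z)$ only in the identity. Two
  integer matrices of determinant $\ell$ with the same image, or the same
  kernel, differ on one side by an element of $\SL_2(\Z)$. Hence the
  $\gamma_i$ have distinct images and distinct kernels. By
  Lemma~\ref{lem:hecke} we have $\kappa\ell \leq k \leq \ell+1$ for large
  $\ell$.

  Let $R_i' \subset R_{\gamma_i}$ consist of the quartics with exactly one
  root in $\PP^1(\F_\ell)$. These sets are disjoint, and each has
  $\ell$-adic measure $(\ell-1)(\ell^3-\ell)/(3\ell^5) \geq 1/(4\ell)$.
  Replacing $\psi$ by $\psi^{(\ell)}$ we find that
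  \begin{equation}\label{lower}
    \sum_i \int_{R_i'} \psi \, d\mu
    \geq \frac{kc}{4\ell} - \|\psi - \psi^{(\ell)}\|_1.
  \end{equation}
  By Lemma~\ref{lem:twist}(i) and~\eqref{push}, almost every $g \in R_i'$
  with $\phi_\cA(g) > 0$ satisfies $\gamma_i \cdot g \in B_s$.
  Substituting $g' = \sigma \cdot g$, we see that the left hand side
  of~\eqref{lower} is at most
  \[ \sum_i \nu\big\{ g' \in R_{\gamma_i^*\sigma^{-1}} :
     \gamma_i^*\sigma^{-1} \cdot g' \in \ell^{-1} * B_s \big\}. \]
  The set $\ell^{-1} * B_s$ is $\nu$-null by
  Definition~\ref{def:adm}(ii). So Lemma~\ref{lem:move} bounds this sum by
  $kc/(5\ell) + \eps_\ell$. Since $k/\ell \geq \kappa$, we reach a
  contradiction when $\ell$ is large.
\end{proof}

\begin{lemma}\label{lem:descend}
  If $s \geq 2$ and $\nu(B_{s-1}) = 0$ then $\nu(B_s) = 0$.
\end{lemma}

\begin{proof}
  Suppose that $c = \int \phi_s \, d\nu$ is positive, and let $M$ be a
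  large factorial. For a prime $\ell \equiv 1 \pmod M$ let $\psi_\ell$ be
  the limiting density of the $M$-tame $g \in \cS_s$ for which $\ell$ is
  lowering. By Lemmas~\ref{lem:tame} and~\ref{lem:lowering}
  and~\eqref{small}, a sufficiently large finite set $\cP$ of such primes
  satisfies
  \[ \sum_{\ell \in \cP} \int \psi_\ell \, d\nu
     \geq \frac{|\cP|}{10} \cdot \frac{c}{2}. \]
  We choose $\ell \in \cP$ with $\int \psi_\ell \, d\nu \geq c/20$.

  Let $\gamma_0,\ldots,\gamma_\ell$ be integer matrices of determinant
  $\ell$ with distinct images. Then $\psi_\ell$ vanishes outside the union
  of the $R_{\gamma_i}$. By Lemma~\ref{lem:twist}(ii) and~\eqref{push},
  almost every $g \in R_{\gamma_i}$ with $\psi_\ell(g) > 0$ satisfies
  $\gamma_i \cdot g \in B_{s-1}$. Therefore
  \begin{equation}\label{active}
    \frac{c}{20} \leq \sum_{i=0}^{\ell}
    \nu\{ g \in R_{\gamma_i} : \gamma_i \cdot g \in B_{s-1} \}.
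  \end{equation}

  Choose $\sigma_i \in \SL_2(\R) \times \SL_2(\Zh)$ such that
  $\sigma_i\gamma_i^*$ has component $1$ at the real place and
  $\diag(\ell,1)$ at every prime $p \neq \ell$. At $\ell$ we choose the
  $\sigma_i$ so that the $\sigma_i\gamma_i^*$ have distinct kernels. Left
  multiplication does not change the image, so
  $R_{\sigma_i\gamma_i^*} = R_{\gamma_i}$. The condition
  $\gamma_i \cdot g \in B_{s-1}$ says that $\sigma_i\gamma_i^* \cdot g$
  lies in $Z_i = \ell^{-1} * (\sigma_i \cdot B_{s-1})$. These sets are
  $\nu$-null by Lemma~\ref{lem:neutral} and Definition~\ref{def:adm}(ii).

  The elements $\overline{\sigma_i\gamma_i^*}$ are all equal, say to
  $\theta$. Lemma~\ref{lem:move} and~\eqref{active} give
  \[ c/20 \leq 2\delta(\theta) + \eps_\ell. \]
  Now $\theta$ has real component $1$ and is congruent to $1$ mod $M$, and
  $\ell > M$. So the right hand side tends to $0$ as $M \to \infty$, which
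  is a contradiction.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:step2}}
  Suppose that $\int \phi_1 \, d\nu = 0$. By Lemma~\ref{lem:descend} we
  have $\int \phi_s \, d\nu = 0$ for all $s$. Let $\cA$ be the set of all
  locally soluble $f \in V(\Z)$. It differs from $\bigcup_s \cS_s$ by a
  set of density zero. So Lemma~\ref{lem:sparse} and~\eqref{small} give
  $\int \phi_\cA \, d\nu = 0$.

  Let $\cA_M$ be the set of $f \in V(\Z)$ that are soluble over $\R$ and
  over $\Q_p$ for all $p \mid M$. Solubility is locally constant away from
  $\Delta = 0$, so $\phi_{\cA_M} = 1$ almost everywhere on
  $\cV^{\rm sol}$. By Lemma~\ref{lem:local}, every $M$-tame member of
  $\cA_M$ lies in $\cA$. Letting $M \to \infty$, and using
  Lemma~\ref{lem:tame} and~\eqref{small}, we obtain
  $\int \phi_\cA \, d\nu \geq \nu(\cV^{\rm sol}) > 0$. This contradiction
  proves the proposition, and with it Theorem~\ref{thm:main}.
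\end{proofof}

\end{document}
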